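# The Best Constant in Grothendieck's Theorem for Operator Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every jointly completely bounded bilinear form $U$ on a pair of $C^*$-algebras is a sum $u+v$ with $\|u\|_{cb}+\|{}^tv\|_{cb}\le\frac\pi2\|U\|_{jcb}$, and that $\pi/2$ is best possible, already for matrix algebras. This determines the constant in Blecher's conjecture, for which Haagerup and Musat obtained the bound $2$. When one or both algebras are replaced by exact operator spaces, the best constants are $3\pi/4$ and $4$ respectively. For completely bounded maps into $OH$ the best constant is $3\pi/8$, which answers a question of Haagerup and Musat. Our main example also proves a conjecture of Wan and Wu on bimodule maps.

## Introduction.

Seventy years after Grothendieck's Résumé [G], the best constant in his inequality is still unknown (see [HJM] for recent bounds in the complex case). For the non-commutative inequality of Pisier and Haagerup [P1, H], which concerns *bounded* forms, the best constant was found in [HI]. The goal of this paper is to find it for *jointly completely bounded* forms.

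Let $E,F$ be operator spaces and let $U\colon E\times F\to\mathbb C$ be bilinear. We write $\|U\|_{jcb}$ for the c.b. norm of the associated map $E\to F^*$. This is the least $C$ such that
$$\Big\|\sum U(a_k,b_l)\,\xi_k\otimes\eta_l\Big\|\le C\Big\|\sum a_k\otimes\xi_k\Big\|\,\Big\|\sum b_l\otimes\eta_l\Big\|\tag{0.1}$$
for all $a_k\in E$, $b_l\in F$ and all matrices $\xi_k,\eta_l$. We call $U$ j.c.b. if this is finite. The Christensen–Sinclair norm $\|u\|_{cb}$ of a form $u$ is the least $C$ such that
$$\Big|\sum u(a_i,b_i)\Big|\le C\Big\|\sum a_ia_i^*\Big\|^{1/2}\Big\|\sum b_i^*b_i\Big\|^{1/2}.\tag{0.2}$$
With ${}^tv(b,a)=v(a,b)$, put
$$\|U\|_\mu=\inf\{\|u\|_{cb}+\|{}^tv\|_{cb}\ :\ U=u+v\}.$$
One always has $\|U\|_{jcb}\le\|U\|_\mu$. Blecher [B] conjectured that on $C^*$-algebras, conversely,
$$\|U\|_\mu\le K\|U\|_{jcb}\tag{0.3}$$
for a universal $K$. Effros and Ruan [ER] made a conjecture in terms of states which is equivalent to this one up to the value of the constant.

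Pisier and Shlyakhtenko [PS] proved (0.3) when one of the algebras is exact. They also proved it for any two exact operator spaces $E,F$. There their inequality (0.13) gives $K=4\,ex(E)\,ex(F)$, where $ex$ is the exactness constant (see also [RV]). Haagerup and Musat [HM1] then treated arbitrary $C^*$-algebras. They obtained $U=u+v$ with
$$\max\{\|u\|_{cb},\|{}^tv\|_{cb}\}\le\|U\|_{jcb},\tag{0.4}$$
whence $K\le2$. Regev and Vidick [RV] gave an elementary proof with the same constant. The matricial form of (0.3) is false [AJP].

The constant $1$ in (0.4) is optimal [HM1], but this does not settle the following.

**Problem 0.1.** *What is the best constant $K$ in (0.3)?*

For a c.b. map $T$ from a $C^*$-algebra $A$ to the operator Hilbert space $OH(I)$, the results of [PS, HM1] give states $f_1,f_2$ with
$$\forall a\in A\qquad\|Ta\|\le C_0\|T\|_{cb}\,f_1(aa^*)^{1/4}f_2(a^*a)^{1/4}.\tag{0.5}$$
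Haagerup and Musat showed that the best constant satisfies $1<C_0\le\sqrt2$, and asked in [HM2, §7]:

**Problem 0.2.** *What is the best constant $C_0$ in (0.5)?*

We will show that $K=\pi/2$ and $C_0=3\pi/8$. Let $d\sigma(y)=\frac1{2\pi}\sqrt{4-y^2}\,dy$ be the semicircle law on $[-2,2]$. For $s,t>0$ define
$$\Theta(s,t)=\Big(\int\frac{d\sigma(y)}{\sqrt{(s+t)^2-st\,y^2}}\Big)^{-1}.$$
Thus $\Theta(s,t)<s+t$ and $\Theta(1,1)=\pi/2$. Our main results are the following.

**Theorem 0.3.** *Let $A,B$ be $C^*$-algebras and let $U\colon A\times B\to\mathbb C$ be j.c.b. Let $(a_i,b_i)$ be a finite sequence in $A\times B$, and let $\lambda_i,s,t>0$ satisfy*
$$\Big\|\sum\lambda_i^{-1}a_ia_i^*\Big\|,\ \Big\|\sum\lambda_ib_i^*b_i\Big\|\le s,\qquad\Big\|\sum\lambda_ia_i^*a_i\Big\|,\ \Big\|\sum\lambda_i^{-1}b_ib_i^*\Big\|\le t.\tag{0.6}$$
*Then $\big|\sum U(a_i,b_i)\big|\le\Theta(s,t)\,\|U\|_{jcb}$.*

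The theorem of [HM1] is equivalent to this statement with $s+t$ in place of $\Theta(s,t)$.

**Theorem 0.4.** *Every form $U$ on a pair of $C^*$-algebras with $\|U\|_{jcb}\le1$ is a sum $u+v$ with*
$$\|u\|_{cb}\le1,\qquad\|{}^tv\|_{cb}\le1,\qquad\|u\|_{cb}+\|{}^tv\|_{cb}\le\pi/2.$$

**Theorem 0.5.** *For every $K<\pi/2$ there are an integer $N$ and a form $U$ on $M_N\times M_N$ with $\|U\|_\mu>K\|U\|_{jcb}$.*

**Theorem 0.6.** *Let $A$ be a $C^*$-algebra and let $E,F$ be exact operator spaces.*

*(i) Every j.c.b. form on $A\times F$ satisfies $\|U\|_\mu\le\frac{3\pi}4\,ex(F)\,\|U\|_{jcb}$.*

*(ii) The factor $3\pi/4$ cannot be lowered. Nor can the factor $4$ in the known bound $\|U\|_\mu\le4\,ex(E)\,ex(F)\|U\|_{jcb}$ for forms on $E\times F$.*

Write $\|\ \|_\wedge$ for the operator space projective norm and $\|\ \|_h$ for the Haagerup norm. In Blecher's original formulation, the result reads as follows.

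**Corollary 0.7.** *For all $C^*$-algebras $A,B$ and all $w\in A\otimes B$,*
$$\|w\|_\wedge\le\tfrac\pi2\max\{\|w\|_h,\|{}^tw\|_h\}.$$
*The constant is optimal for $A=B=B(\ell_2)$.*

The closest earlier work is that of Wan and Wu [WW], on bimodule maps over irreducible inclusions of finite factors. They proved a Grothendieck inequality for such maps with constant $\pi/2$, and conjectured that it is sharp. For positive maps they found the sharp constant $(3\pi/8)^2$, which also occurs in [BKS]. Our upper bounds combine the free variables of [PS] with the reduction of [RV]. When $s=t$, our test functions are those of [WW].

The main new step is the lower bound. We show that the multiplier $\sin(\pi k/2)$, acting on the free chaos of degree $k$, has c.b. norm at most $2/\pi$ from $L_\infty$ to $L_1$ (Proposition 2.7). This multiplier is the free analogue of König's bilinear form, studied in [BMMN]. Problem 0.2 is solved in §3, and the conjecture of [WW] is proved in §4. We make no claim that $\Theta(s,t)$ is optimal when $s\ne t$.

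## §1. Background

We refer to [P2] for operator spaces and to [VDN, BoKS] for free semicircular systems. Scalar products are linear in the first variable. On matrices, $\mathrm{Tr}$ is the usual trace and $\mathrm{tr}$ the normalized one.

**1.1.** The norms $\|\ \|_{jcb}$ and $\|\ \|_{cb}$ are dual to $\|\ \|_\wedge$ and $\|\ \|_h$. By [PS, Proposition 1.7], any $w\ne0$ in $E\otimes F$ can be written as $\sum a_i\otimes b_i$ so that, for some $\lambda_i>0$,
$$\Big\|\sum a_ia_i^*\Big\|\,\Big\|\sum b_i^*b_i\Big\|=\|w\|_h^2,\qquad\Big\|\sum\lambda_i^2a_i^*a_i\Big\|\,\Big\|\sum\lambda_i^{-2}b_ib_i^*\Big\|=\|{}^tw\|_h^2.$$
Replace $(a_i,b_i,\lambda_i)$ by $(c\lambda_i^{1/2}a_i,\ c^{-1}\lambda_i^{-1/2}b_i,\ c'\lambda_i)$ for suitable $c,c'>0$. Then (0.6) holds with $s=\|w\|_h$ and $t=\|{}^tw\|_h$.

Let $\mathfrak n$ be a norm on $\mathbb R^2$ invariant under changes of signs, and suppose $|\langle U,w\rangle|\le\mathfrak n(\|w\|_h,\|{}^tw\|_h)$ for all $w$. The Hahn–Banach theorem in the $\mathfrak n$-direct sum of $E\otimes_hF$ and $F\otimes_hE$ gives $U=u+v$ with
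$$\forall s,t\ge0\qquad s\|u\|_{cb}+t\|{}^tv\|_{cb}\le\mathfrak n(s,t).\tag{1.1}$$
In the other direction, (0.2) gives for self-adjoint $a_j,b_j$
$$\Big|\sum U(a_j,b_j)\Big|\le\|U\|_\mu\Big\|\sum a_j^2\Big\|^{1/2}\Big\|\sum b_j^2\Big\|^{1/2}.\tag{1.2}$$

**1.2.** We denote by $\overline E$ the complex conjugate of $E$, and by $S_2^d$ the space $M_d$ with its Hilbert–Schmidt norm. For $\xi_k,\eta_k\in M_d$,
$$\Big\|\sum\xi_k\otimes\bar\eta_k\Big\|=\sup\Big\{\Big|\sum\mathrm{Tr}(\alpha\xi_k\beta\eta_k^*)\Big|\ :\ \|\alpha\|_2,\|\beta\|_2\le1\Big\}.\tag{1.3}$$
An orthonormal basis $(\varepsilon_j)$ of $OH$ satisfies $\|\sum\varepsilon_j\otimes y_j\|^2=\|\sum y_j\otimes\bar y_j\|$. The scalar product has j.c.b. norm $1$ on $OH\times\overline{OH}$.

**1.3.** The full Fock space $\mathcal F$ over $\mathbb C^n$ has an orthonormal basis $(e_p)$ indexed by the words $p$ in the letters $1,\dots,n$. Put $\Omega=e_\emptyset$ and $\ell(p)e_q=e_{pq}$, and let $x_j=\ell(j)+\ell(j)^*$.

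Let $\mathcal P$ be the unital algebra generated by the $x_j$, and let $\mathcal S$ be its norm closure. The state $\tau=\langle\,\cdot\,\Omega,\Omega\rangle$ is a faithful trace on $\mathcal S''$, and each $x_j$ has law $\sigma$. The algebra $\mathcal S$ is exact, since it lies in the nuclear Cuntz–Toeplitz algebra. The triangle inequality gives
$$\Big\|\sum a_j\otimes x_j\Big\|\le\Big\|\sum a_j^*a_j\Big\|^{1/2}+\Big\|\sum a_ja_j^*\Big\|^{1/2},\qquad\Big\|\sum x_j^2\Big\|\le(\sqrt n+1)^2.\tag{1.4}$$

Let $\check p$ denote the word $p$ reversed. The Wick products
$$W(p)=\sum_{p=p'c}\ell(p')\,\ell(\check c)^*$$
form a linear basis of $\mathcal P$. They satisfy $W(p)\Omega=e_p$ and $W(p)^*=W(\check p)$. For $0<r<1$, the map $\Gamma_r\colon W(p)\mapsto r^{\mathrm{length}(p)}W(p)$ extends to a unital completely positive map on $\mathcal S$.

**1.4.** By [HT], almost every realization of $n$ independent normalized GUE matrices $g_j=g_j^{(N)}\in M_N$ has the following property. If $\pi_N\colon\mathcal P\to M_N$ is the unital $*$-homomorphism with $\pi_N(x_j)=g_j$, then
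$$\mathrm{tr}\,\pi_N(P)\to\tau(P)\quad(P\in\mathcal P),\qquad\|(id\otimes\pi_N)(P)\|\to\|P\|\quad(P\in M_k\otimes\mathcal P).$$
We fix a realization such that both $(g_j)$ and $({}^tg_j)$ have this property. By (1.4) and the definition of $ex(F)$, any $b_1,\dots,b_n$ in an exact space $F$ satisfy
$$\limsup_N\Big\|\sum b_j\otimes{}^tg_j\Big\|\le ex(F)\Big(\Big\|\sum b_j^*b_j\Big\|^{1/2}+\Big\|\sum b_jb_j^*\Big\|^{1/2}\Big).\tag{1.5}$$

**1.5.** The following construction is due to Regev and Vidick [RV]. Let $H_d=\sum_{k\le d}1/k$ and $z_k=(kH_d)^{-1/2}$. On $M_d\times M_d$ put $\omega_d(\xi,\eta)=\sum z_kz_l\,\xi_{kl}\eta_{kl}$. This is a vector state evaluated at $\xi\otimes\eta$. Hence the form $U\otimes\omega_d$ on $M_d(E)\times M_d(F)$ has j.c.b. norm at most $\|U\|_{jcb}$.

Given $\lambda>0$, let $m_{kl}$ be the length of $[k-1,k)\cap[(l-1)\lambda^2,l\lambda^2)$. Put $L_{kl}=L_{kl}(\lambda)=(m_{kl}/\lambda)^{1/2}e_{kl}$ for $k,l\le d$. Then
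$$\sum L_{kl}L_{kl}^*\le\lambda^{-1},\qquad\sum L_{kl}^*L_{kl}\le\lambda,\qquad\lim_{d\to\infty}\sum\omega_d(L_{kl},L_{kl})=1.\tag{1.6}$$
Indeed, the last sum equals $(\lambda H_d)^{-1}\int_0^{d\min(1,\lambda^2)}(\lceil x\rceil\lceil x/\lambda^2\rceil)^{-1/2}dx$, and the integrand is asymptotic to $\lambda/x$.

## §2. Proofs

We begin with the upper bounds. For an operator $X$ and a continuous function $\psi$ on $[0,\infty)$, write $X^\psi=X\psi(X^*X)$. This is a contraction whenever $x|\psi(x)|^2\le1$ for all $x$. Let $\nu$ be the image of $\sigma$ under $y\mapsto s+t+\sqrt{st}\,y$. It is symmetric in $s,t$ and is supported in $\Delta=[0,(\sqrt s+\sqrt t)^2]$.

**Lemma 2.1.** *Let $(a_j)$ be a finite family in a unital $C^*$-algebra $A$, with $\|\sum a_ja_j^*\|<s$ and $\|\sum a_j^*a_j\|<t$. Then $(a_j\otimes1)$ can be enlarged to a finite family in $A\otimes_{\min}B(\ell_2)$ satisfying*
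$$\sum a_ja_j^*=s1,\qquad\sum a_j^*a_j=t1.\tag{2.1}$$

**Proof.** The elements $h=s-\sum a_ja_j^*$ and $k=t-\sum a_j^*a_j$ are positive and invertible. So for large $m$ the system $h'+k'/m=h$, $k'+h'/m=k$ has a solution with $h',k'\ge0$. Take isometries $S_1,\dots,S_m$ on $\ell_2$ with $\sum S_iS_i^*=1$. Adjoin the elements $(h'/m)^{1/2}\otimes S_i^*$ and $(k'/m)^{1/2}\otimes S_i$ for $i\le m$. ∎

**Lemma 2.2.** *Assume (2.1) and let $X=\sum a_j\otimes x_j$. Then $X^*X$ has spectrum in $\Delta$, and for every continuous $\psi$,*
$$(id\otimes\tau)\big(X^\psi(1\otimes x_j)\big)=a_j\int\psi\,d\nu.$$

**Proof.** The first assertion follows from (1.4). We may therefore assume that $\psi$ is a polynomial. Let $A\subset B(H)$, and let $\iota\colon H\to H\otimes\mathcal F$ be the map $h\mapsto h\otimes\Omega$. Put $S=\sum a_j\otimes\ell(j)$ and $T=\sum a_j^*\otimes\ell(j)$. Then
$$X=S+T^*,\qquad S^*S=t,\qquad T^*T=s,\qquad S^*\iota=T^*\iota=0.$$
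Let $V_k=(st)^{-k/2}(ST)^kS\iota$ and $V_{-1}=0$. These relations give $X\iota=V_0$ and
$$XX^*V_k=(s+t)V_k+\sqrt{st}\,(V_{k+1}+V_{k-1}).$$
The Jacobi matrix on the right has spectral measure $\nu$ at its first basis vector. Hence $X^\psi\iota=\psi(XX^*)V_0=\sum c_kV_k$, with scalars $c_k$ and $c_0=\int\psi\,d\nu$.

Now $V_k$ involves only words of length $2k+1$. So $\iota^*(1\otimes x_j)X^\psi\iota=c_0a_j$, and we conclude because $\tau$ is a trace. ∎

Given a form $U$ on $A\times F$, define $U_N$ on $M_N(A)\times M_N(F)$ by
$$U_N(a\otimes\xi,\,b\otimes\eta)=U(a,b)\,\mathrm{tr}(\xi\,{}^t\eta).$$
As in 1.5, $\|U_N\|\le\|U\|_{jcb}$.

**Lemma 2.3.** *Assume (2.1) and let $b_j\in F$. Put $X_N=\sum a_j\otimes g_j$ and $Y_N=\sum b_j\otimes{}^tg_j$. Let $\psi,\chi$ be continuous.*

*(i) $U_N(X_N^\psi,Y_N)\to\int\psi\,d\nu\cdot\sum U(a_j,b_j)$.*

*(ii) If $F$ is a $C^*$-algebra and $\psi$ vanishes on $\Delta$, then $U_N(X_N^\psi,Y_N^\chi)\to0$.*

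*The same holds with the roles of the two variables exchanged.*

**Proof.** For $b\in F$ and $P\in\mathcal P$ we have
$$U_N\big(X_N^\psi,\ b\otimes{}^t\pi_N(P)\big)\to U\big((id\otimes\tau)(X^\psi(1\otimes P)),\ b\big).$$
For polynomial $\psi$ this is the convergence of moments in 1.4. The general case follows by uniform approximation, since the $X_N$ are uniformly bounded.

Lemma 2.2 now gives (i). In (ii) we have $X^\psi=0$. This gives the result for polynomial $\chi$, and then for all $\chi$ by approximation. The last assertion holds because 1.4 also applies to $({}^tg_j)$. ∎

**Proof of Theorem 0.3.** We make three reductions, none of which increases $\|U\|_{jcb}$.

(a) Replace $U$ by $U\otimes\omega_d$, and each pair $(a_i,b_i)$ by the pairs $(a_i\otimes L_{kl}(\lambda_i),\ b_i\otimes L_{kl}(\lambda_i))$. By (1.6), letting $d\to\infty$, it suffices to treat the case $\lambda_i=1$. By scaling, we may assume that the inequalities (0.6) are strict.

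(b) We may assume that $A$ and $B$ are unital. Indeed, consider the forms $U(ea,fb)$ on the unitizations, where $e,f$ run through approximate units.

(c) Extend $U$ to $(A\otimes_{\min}B(\ell_2))\times(B\otimes_{\min}B(\ell_2))$ by slicing with a state. Enlarge $(a_j)$ and $(b_j)$ by Lemma 2.1, pairing each new element with $0$. We then have
$$\sum a_ja_j^*=s,\qquad\sum b_j^*b_j=s,\qquad\sum a_j^*a_j=t,\qquad\sum b_jb_j^*=t.$$

Let $\alpha=(2(s+t))^{-1/2}$, so that $\Delta\subset[0,\alpha^{-2}]$. For $L>0$ put
$$\psi_1(x)=\min\{\alpha,x^{-1/2}\},\qquad\psi_2(x)=\min\{L,(x^{-1}-\alpha^2)_+^{1/2}\}.$$
Then $x(\psi_1^2+\psi_2^2)\le1$. So the two numbers $U_N(X_N^{\psi_1\pm i\psi_2},Y_N^{\psi_2\mp i\psi_1})$ have modulus at most $\|U\|_{jcb}$. Their average is
$$U_N(X_N^{\psi_1},Y_N^{\psi_2})+U_N(X_N^{\psi_2},Y_N^{\psi_1}).$$
By Lemma 2.3 (ii), replacing $\psi_1$ by the constant $\alpha$ changes this by $o(1)$. By Lemma 2.3 (i) we obtain
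$$2\alpha\int\psi_2\,d\nu\cdot\Big|\sum U(a_j,b_j)\Big|\le\|U\|_{jcb}.$$
As $L\to\infty$, the factor $2\alpha\int\psi_2\,d\nu$ increases to
$$\frac1{s+t}\int\Big(\frac{s+t-\sqrt{st}\,y}{s+t+\sqrt{st}\,y}\Big)^{1/2}d\sigma(y)=\frac1{s+t}\int\frac{s+t-\sqrt{st}\,y}{\sqrt{(s+t)^2-st\,y^2}}\,d\sigma(y).$$
Since $\sigma$ is symmetric, this is $1/\Theta(s,t)$. ∎

**Lemma 2.4.** *We have $\Theta(s,t)\le\max(s,t)+(\frac\pi2-1)\min(s,t)$.*

**Proof.** Let $c=\frac\pi2-1$ and $I(t)=1/\Theta(1,t)$. By symmetry and homogeneity, we must show $(1+ct)I(t)\ge1$ for $0<t\le1$. Put
$$c_k=4^{-k}\binom{2k}k,\qquad d_k=\frac{c_{k+1}}{c_k}=\frac{2k+1}{2k+2},\qquad f_k(t)=t^{2k}(1-d_kt).$$
Substitute $y=2\cos(\theta/2)$ and use $(1-z)^{-1/2}=\sum c_kz^k$. For $t<1$ this gives
$$I(t)=\frac1{2\pi}\int_0^{2\pi}\frac{1-\cos\theta}{|1-te^{i\theta}|}\,d\theta=\sum c_k^2f_k(t),\qquad1-I(t)=t\sum c_k^2d_kf_k(t).$$
Moreover $f_k(t)\le(2-t)f_k(1)$, with equality for $k=0$, because
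$$(2k+2)\big[(2-t)f_k(1)-f_k(t)\big]=(1-t)\Big[1+\sum_{j=0}^{2k-1}t^j-(2k+1)t^{2k}\Big].$$
As $c_k^2f_k(1)=O(k^{-2})$, both series identities extend by continuity to $t=1$. Since $c<d_k$ for $k\ge1$,
$$(1+ct)I(t)-1=t\sum c_k^2(c-d_k)f_k(t)\ge t(2-t)\sum c_k^2(c-d_k)f_k(1).$$
The last sum is $(1+c)I(1)-1=0$. ∎

**Proof of Theorem 0.4.** By 1.1, Theorem 0.3 and Lemma 2.4, we obtain (1.1) with $\mathfrak n(s,t)=\max(s,t)+(\frac\pi2-1)\min(s,t)$. Take $(s,t)=(1,0)$, $(0,1)$ and $(1,1)$. ∎

We turn to the lower bound. Fix a nonempty set $\Lambda$ of letters, and let $|p|$ be the number of letters of the word $p$ that lie in $\Lambda$. (Except in §4, we only need the case where $\Lambda$ contains all letters, so that $|p|$ is the length.) Define operators on $\mathcal F$ by
$$Je_p=\sin(\pi|p|/2)\,e_p,\qquad Re_p=i^{|p|}e_p.$$
We also let $J$ act on $\mathcal P\otimes M_d$, by $J(W(p)\otimes z)=\sin(\pi|p|/2)\,W(p)\otimes z$. This action commutes with taking adjoints.

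Call $Z=\sum W(p)\otimes z_p$ *odd* if only words with $|p|$ odd occur, that is, if $R^2ZR^2=-Z$. Put
$$\widetilde W(p)=\sum_{p=p'c}(-1)^{|c|}\ell(p')\ell(\check c)^*,\qquad\widetilde Z=\sum\widetilde W(p)\otimes z_p.$$
We have $RW(p)R^*=i^{|p|}\widetilde W(p)$. For odd $a$ this gives $RaR^*=i\,\widetilde{Ja}$, and hence
$$\|\widetilde{Ja}\|=\|a\|.\tag{2.2}$$

Let $\varphi=\tau\otimes\mathrm{Tr}$. We let $B(\mathcal F)\otimes M_d$ act on $\mathcal F\otimes S_2^d$, with $M_d$ acting by left multiplication, and we write $\Omega$ for $\Omega\otimes1$. Thus $\langle X\Omega,Y\Omega\rangle=\varphi(Y^*X)$ for $X,Y\in\mathcal S\otimes M_d$.

The first identity in the next lemma is the key point.

**Lemma 2.5.** *Let $Z,Y\in\mathcal P\otimes M_d$ be odd and self-adjoint, and let $\gamma\in M_d$. Then*
$$\mathrm{Re}\,\langle\widetilde ZY\Omega,\ YZ\Omega\rangle=0,\qquad\langle\widetilde ZY\Omega,\ \gamma\Omega\rangle=-\varphi(\gamma^*ZY).$$

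**Proof.** We have $W(p)e_q=\sum e_{p'q'}$, summed over the decompositions $p=p'c$, $q=\check cq'$. The vector $\widetilde W(p)e_q$ is the same sum with signs $(-1)^{|c|}$. The vector $\Omega$ can occur only for $c=p$, and then its sign is $-1$ if $|p|$ is odd. This proves the second identity.

For odd $Z_1,\dots,Z_4$, consider the 4-linear expression
$$Q(Z_1,Z_2,Z_3,Z_4)=\langle\widetilde Z_1Z_2\Omega,\ (Z_3Z_4)^*\Omega\rangle.$$
Suppose $Z_k=W(p_k)\otimes z_k$, and write the four words in order around a circle. Call *diagram* a non-crossing pairing of all their letters in which each pair joins equal letters from different words. Let $m_{kl}$ be the number of pairs joining $p_k$ to $p_l$ whose letter lies in $\Lambda$.

In a diagram, the pairs between $p_1$ and $p_2$ match a final segment of $p_1$ with an initial segment of $p_2$. The same holds for $p_3$ and $p_4$. The rest of $p_1p_2$ is matched in reverse order with the rest of $p_3p_4$. So diagrams correspond exactly to the nonzero terms in the expansion of $Q$, and
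$$Q(Z_1,Z_2,Z_3,Z_4)=\mathrm{Tr}(z_1z_2z_3z_4)\sum_{\text{diagrams}}(-1)^{m_{12}}.\tag{2.3}$$

Since pairs do not cross, either $m_{24}=0$ or $m_{13}=0$. In the first case $m_{12}+m_{23}=|p_2|$ and $m_{34}+m_{41}=|p_4|$ are odd. In the second case $m_{41}+m_{12}=|p_1|$ and $m_{23}+m_{34}=|p_3|$ are odd. In both cases
$$(-1)^{m_{12}}+(-1)^{m_{23}}+(-1)^{m_{34}}+(-1)^{m_{41}}=0.$$
By (2.3), the sum of $Q$ over the four cyclic permutations of its arguments therefore vanishes. In particular
$$Q(Z,Y,Z,Y)+Q(Y,Z,Y,Z)=0.$$
Reflecting the circle in (2.3) gives $\overline{Q(Z_1,Z_2,Z_3,Z_4)}=Q(Z_2^*,Z_1^*,Z_4^*,Z_3^*)$. So the two terms above are complex conjugates, which is the first identity. ∎

**Lemma 2.6.** *Let $a\in\mathcal P\otimes M_d$ be an odd self-adjoint contraction and let $\beta\ge0$ in $M_d$. Put $\rho=\beta^2$ and $Z=\beta(Ja)\beta$. Then*
$$\varphi(\rho|Z|)\le\tfrac2\pi\,\mathrm{Tr}(\rho^2).$$

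**Proof.** Fix $r>0$ and put
$$Y=Z(r^2+Z^2)^{-1},\qquad G=ZY=YZ,\qquad\gamma=\rho(r+\rho)^{-1}.$$
Since $Y$ is a norm limit of real odd polynomials in $Z$, Lemma 2.5 applies to it. As $\widetilde Z=\beta\,\widetilde{Ja}\,\beta$, we get
$$\varphi(\gamma G)=\mathrm{Re}\,\langle\widetilde ZY\Omega,\,(G-\gamma)\Omega\rangle=\mathrm{Re}\,\langle\widetilde{Ja}\,\beta Y\Omega,\ \beta(G-\gamma)\Omega\rangle.$$
By (2.2) and the arithmetic–geometric mean inequality,
$$2r\,\varphi(\gamma G)\le r^2\varphi(\rho Y^2)+\varphi(\rho(G-\gamma)^2).$$
Now $r^2Y^2+G^2=G$, and $\gamma$ commutes with $\rho$. So the right side equals
$$\varphi(\rho G)-2\varphi(\rho\gamma G)+\mathrm{Tr}(\rho\gamma^2).$$
Since $(r+\rho)\gamma=\rho$, the inequality becomes
$$\varphi\big(\rho\,Z^2(r^2+Z^2)^{-1}\big)\le\mathrm{Tr}\big(\rho^3(r+\rho)^{-2}\big).$$
Integrating over $r\in(0,\infty)$ gives $\frac\pi2\varphi(\rho|Z|)\le\mathrm{Tr}(\rho^2)$. ∎

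**Proposition 2.7.** *The form $U(a,\bar b)=\langle Ja\Omega,b\Omega\rangle$ on $\mathcal S\times\overline{\mathcal S}$ satisfies $\|U\|_{jcb}\le2/\pi$.*

**Proof.** By (0.1) and (1.3), $\|U\|_{jcb}$ is the supremum of $|\varphi(\alpha(Ja)\beta b^*)|$ over all $d$, all contractions $a,b\in\mathcal P\otimes M_d$, and all $\alpha,\beta$ in the unit ball of $S_2^d$. So we must show that $\varphi(|\alpha(Ja)\beta|)\le2/\pi$.

Passing to
$$\begin{pmatrix}0&a\\a^*&0\end{pmatrix}\quad\text{and}\quad\frac1{\sqrt2}\begin{pmatrix}\alpha^*&0\\0&\beta\end{pmatrix},$$
we may assume $a=a^*$ and $\alpha=\beta^*$. Replacing $a$ by $(a-R^2aR^2)/2$ does not change $Ja$, so we may also assume that $a$ is odd.

Fix such an $a$, and let $\kappa$ be the maximum of $\varphi(|\beta^*(Ja)\beta|)$ over $\|\beta\|_2=1$. By polar decomposition, it is attained at some $\beta\ge0$. Let $\rho$ and $Z$ be as in Lemma 2.6. For real $\epsilon$, testing with $\beta(1+\epsilon\rho)$ gives
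$$\varphi\big(\mathrm{sign}(Z)\,(1+\epsilon\rho)Z(1+\epsilon\rho)\big)\le\kappa\,\mathrm{Tr}\big(\rho(1+\epsilon\rho)^2\big).$$
Both sides are real polynomials in $\epsilon$, and they agree at $0$. So their derivatives at $0$ agree, that is,
$$\varphi(\rho|Z|)=\kappa\,\mathrm{Tr}(\rho^2).$$
Lemma 2.6 now gives $\kappa\le2/\pi$. ∎

From now until §4, $|p|$ is the length of $p$. Then $U(x_j,\bar x_j)=1$, so (1.2) and (1.4) give $\|U\|_\mu\ge n/(\sqrt n+1)^2$. This already shows that $K=\pi/2$ in Problem 0.1.

To pass to matrix algebras we need an approximation lemma, in the spirit of [EJR]. For $a\in\mathcal S\otimes_{\min}D$, where $D$ is a $C^*$-algebra, put $\hat a(p)=(\tau\otimes id)(aW(p)^*)$. For $a\in M_N\otimes M_d$ put $\hat a(p)=(\mathrm{tr}\otimes id)(a\,\pi_N(W(p))^*)$.

**Lemma 2.8.** *Let $a_N\in M_N\otimes M_{d_N}$ be contractions, with $d_N$ arbitrary. Let $m\ge1$ and $\epsilon>0$. There are contractions $a_N'\in\mathcal S\otimes M_{d_N}$ such that $\limsup_N\|\hat a_N(p)-\hat a_N'(p)\|\le\epsilon$ whenever $|p|\le m$.*

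**Proof.** Let $D=\prod M_{d_N}$. Let $C$ be its quotient by the null sequences, acting on $H$ in its universal representation. For $P\in\mathcal P$, let $\vartheta(P)\in C$ be the class of the sequence $(\mathrm{tr}\otimes id)(a_N\pi_N(P))$. We claim that
$$\langle a(P\Omega\otimes h),\ P'\Omega\otimes h'\rangle=\langle\vartheta(PP'^*)h,h'\rangle$$
defines a contraction $a$ on $\mathcal F\otimes H$.

Indeed, over any finite set of words, the matrix $[\vartheta(W(p)W(q)^*)]_{q,p}$ is the class of $(I_N^*\otimes1)a_N(I_N\otimes1)$. Here $M_N$ acts on $L_2(M_N,\mathrm{tr})$ by left multiplication, and $I_Ne_p=\pi_N(W(p))$. Since $\|I_N\|\to1$ by 1.4, the claim follows.

By its definition, $a$ commutes with $C'$ and with the right multiplications by the $x_j$, which generate $\mathcal S'$. Hence $a\in\mathcal S''\,\overline\otimes\,C''$. Its coefficient at $p$ is $\vartheta(W(p)^*)$, the class of $(\hat a_N(p))_N$.

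By Kaplansky's theorem, the tuple $(\vartheta(W(p)^*))_{|p|\le m}$ lies in the weak closure of the convex set
$$\{(\hat b(p))_{|p|\le m}\ :\ b\in\mathcal S\otimes_{\min}C,\ \|b\|\le1\}.$$
It therefore lies in the norm closure. Choose $b$ approximating it within $\epsilon$. Lift $b$ to a contraction under the surjective $*$-homomorphism $\mathcal S\otimes_{\min}D\to\mathcal S\otimes_{\min}C$, and let the $a_N'$ be the coordinates of the lifting. ∎

**Proof of Theorem 0.5.** Fix $0<r<1$ and $m\ge1$, and put
$$V(a,\bar b)=\sum_{|p|\le m}r^{|p|}\sin(\pi|p|/2)\,\hat a(p)\overline{\hat b(p)}\qquad(a,b\in\mathcal S).$$
With $U$ as in Proposition 2.7, we have $|V(a,\bar b)-U(\Gamma_ra,\bar b)|\le r^m\tau(aa^*)^{1/2}\tau(b^*b)^{1/2}$. So this difference has c.b. norm at most $r^m$, and $\|V\|_{jcb}\le2/\pi+r^m$.

The same formula defines a form $V_N$ on $M_N\times\overline{M_N}\cong M_N\times M_N$. Apply Lemma 2.8 to contractions which nearly attain $\|V_N\|_{jcb}$ in (0.1). This gives
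$$\limsup_N\|V_N\|_{jcb}\le\|V\|_{jcb}\le2/\pi+r^m.$$
On the other hand, $V_N(g_j,\bar g_j)\to r$ and $\|\sum g_j^2\|\to\|\sum x_j^2\|$. By (1.2) and (1.4),
$$\liminf_N\|V_N\|_\mu\ge rn/(\sqrt n+1)^2.$$
Choose $r$ close to $1$, then $m$ and $n$ large, and finally $N$ large. ∎

**Proof of Corollary 0.7.** The inequality follows from Theorem 0.4 by duality. If it holds for $B(\ell_2)$ with a constant $K$, then (1.1) gives (0.3) for $B(\ell_2)$. Since $M_N$ is a corner of $B(\ell_2)$, (0.3) then holds for every $M_N$. So $K\ge\pi/2$ by Theorem 0.5. ∎

The remaining lower bounds come from the first chaos $E_n=\mathrm{span}(x_1,\dots,x_n)$. Tracial analogues of the first estimate below appear in [BKS, WW]. The second is a consequence of Lehner's formula [L], but we include its short proof.

**Lemma 2.9.** *The map $T_n\colon\mathcal S\to OH_n$ defined by $T_na=\sum\tau(x_ja)\varepsilon_j$ satisfies*
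$$\|T_n\|_{cb}\le\frac8{3\pi},\qquad\|T_n|_{E_n}\|_{cb}\le\frac12.$$

**Proof.** Let $a\in\mathcal S\otimes M_d$ be a contraction and put $y_j=(\tau\otimes id)(x_ja)$. We must bound $\theta=\|\sum y_j\otimes\bar y_j\|^{1/2}$. Passing to $2\times2$ matrices as before, we may assume $a=a^*$.

The map $\Phi(h)=\sum y_jhy_j$ is then self-adjoint on $S_2^d$, has norm $\theta^2$, and preserves positivity. By the Perron–Frobenius theorem [EH], there is $\beta\ge0$ with $\|\beta\|_2=1$ and $\Phi(\beta)=\theta^2\beta$.

Consider any self-adjoint $Z=\sum x_j\otimes z_j$. For $\zeta\notin[-\|Z\|,\|Z\|]$, the matrix $k=(\tau\otimes id)((\zeta-Z)^{-1})$ satisfies the well-known equation
$$k^{-1}=\zeta-\sum z_jkz_j.\tag{2.4}$$
This is Schur's complement formula, because the compression of $Z$ to $\Omega^\perp$ is a direct sum of $n$ copies of $Z$, one for each last letter.

Suppose $a\in E_n\otimes M_d$, and take $Z=a$ and $\zeta>1$. Then $k>0$, and (2.4) gives
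$$\zeta\,\mathrm{Tr}\beta=\mathrm{Tr}\big(\beta(k^{-1}+\theta^2k)\big)\ge2\theta\,\mathrm{Tr}\beta.$$
Hence $\theta\le1/2$.

For the general case we use the following identity, valid for $r>0$:
$$\tfrac12\varphi\big(\log(1+Z^2/r^2)\big)=\min_{h>0}F_r(h),\tag{2.5}$$
where
$$F_r(h)=r\,\mathrm{Tr}\,h+\tfrac12\sum\mathrm{Tr}(hz_jhz_j)-\log\det(rh)-d.$$
To prove it, let $h_r=(\tau\otimes id)(r(r^2+Z^2)^{-1})$. Odd functions of $Z$ are annihilated by $\tau\otimes id$, so (2.4) at $\zeta=ir$ reads $h_r^{-1}=r+\sum z_jh_rz_j$. Thus $h_r$ is a critical point of $F_r$.

For $H=H^*$, the function $\epsilon\mapsto F_r(h_r^{1/2}e^{\epsilon H}h_r^{1/2})$ is affine plus a nonnegative combination of exponentials, hence convex. So $h_r$ minimizes $F_r$. It follows that both sides of (2.5) have derivative $\mathrm{Tr}\,h_r-d/r$ in $r$. Both tend to $0$ as $r\to\infty$, which proves (2.5).

Now take $z_j=\beta y_j\beta$, and compare $Z$ with $Z_0=x_1\otimes z_0$, where $z_0=\theta\beta^2$. For $h>0$,
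$$\sum\mathrm{Tr}(hz_jhz_j)=\langle\Phi(\beta h\beta),\beta h\beta\rangle\le\theta^2\|\beta h\beta\|_2^2=\mathrm{Tr}(hz_0hz_0).$$
By (2.5) and the formula $\int_0^\infty\log(1+z^2/r^2)\,dr=\pi|z|$, we get
$$\varphi(|Z|)\le\varphi(|Z_0|)=\theta\int|y|\,d\sigma(y)=\frac8{3\pi}\,\theta.$$
Finally $\theta^2=\mathrm{Tr}(\beta\Phi(\beta))=\varphi(Za)\le\varphi(|Z|)$, so $\theta\le8/(3\pi)$. ∎

**Proof of Theorem 0.6.** (i) By 1.1, it suffices to bound $|\sum U(a_i,b_i)|$ under (0.6) with $s=t=1$. Perform reduction (a) from the proof of Theorem 0.3, noting that $ex(M_d(F))=ex(F)$. Perform (b) and (c) in the first variable only.

Let $\psi(x)=\min\{L,x^{-1/2}\}$, so that $X_N^\psi$ is a contraction. Lemma 2.3 (i) and (1.5) give
$$\int\psi\,d\nu\cdot\Big|\sum U(a_j,b_j)\Big|\le2\,ex(F)\|U\|_{jcb}.$$
The assertion follows, since
$$\lim_{L\to\infty}\int\psi\,d\nu=\frac1{2\pi}\int_{-2}^2\sqrt{2-y}\,dy=\frac8{3\pi}.\tag{2.6}$$

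(ii) Consider the form $(a,\bar b)\mapsto\langle T_na,T_nb\rangle$. By Lemma 2.9 and 1.2, its j.c.b. norm is at most $4/(3\pi)$ on $\mathcal S\times\overline{E_n}$, and at most $1/4$ on $E_n\times\overline{E_n}$. In both cases its $\mu$-norm is at least $n/(\sqrt n+1)^2$, by (1.2) and (1.4). Since $ex(E_n)=1$, it remains to let $n\to\infty$. ∎

**Remark 2.10.** When all $\lambda_i=1$, reduction (a) is not needed. Theorem 0.3 then holds with $\|U\|_{jcb}$ replaced by the smaller *tracially bounded* norm $\sup_N\|U_N\|$. By Proposition 2.7, the constant $\Theta(1,1)=\pi/2$ is optimal in that inequality too.

## §3. Some applications

We first solve Problem 0.2. The use of positivity in the proof goes back to Rietz [R].

**Corollary 3.1.** *Let $A$ be a $C^*$-algebra and let $T\colon A\to OH(I)$ be c.b. There are states $f_1,f_2$ on $A$ such that*
$$\forall a\in A\qquad\|Ta\|\le\frac{3\pi}8\,\|T\|_{cb}\,f_1(aa^*)^{1/4}f_2(a^*a)^{1/4}.$$
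*The constant $3\pi/8$ is best possible.*

**Proof.** Assume $\|T\|_{cb}=1$. The form $U(a,\bar b)=\langle Ta,Tb\rangle$ on $A\times\overline A$ is positive semidefinite, and $\|U\|_{jcb}\le1$. Suppose that (0.6) holds with $b_i=\bar a_i$ and $s=t=1$. We claim that $\Sigma=\sum U(a_i,\bar a_i)$ is at most $(3\pi/8)^2$.

Reductions (a), (b) and (c) preserve positivity if we make conjugate choices in the two variables. In (c) we now pair each new $a_j$ with $\bar a_j$, which can only increase $\Sigma$. Then $Y_N=\overline{X_N}$, and $U_N$ is positive semidefinite. With $\psi$ as in (2.6), the Cauchy–Schwarz inequality gives
$$|U_N(X_N^\psi,\overline{X_N})|^2\le U_N\big(X_N^\psi,\overline{X_N^\psi}\big)\,U_N(X_N,\overline{X_N})\le U_N(X_N,\overline{X_N}).$$
By Lemma 2.3 (i), $(\int\psi\,d\nu)^2\,\Sigma^2\le\Sigma$. The claim follows from (2.6).

Rescaling the $a_i$ and the $\lambda_i$, we obtain for all finite families
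$$\sum\|Ta_i\|^2\le\frac12\Big(\frac{3\pi}8\Big)^2\Big(\Big\|\sum\lambda_i^{-1}a_ia_i^*\Big\|+\Big\|\sum\lambda_ia_i^*a_i\Big\|\Big).$$
The usual minimax argument (as in [PS, Proposition 1.3]) gives states $f_1,f_2$ such that, for all $a\in A$ and $\lambda>0$,
$$\|Ta\|^2\le\tfrac12(3\pi/8)^2\big(\lambda^{-1}f_1(aa^*)+\lambda f_2(a^*a)\big).$$
Minimizing over $\lambda$ proves the inequality.

Conversely, suppose that (0.5) holds for the map $T_n$ of Lemma 2.9. Square it and sum over $a=x_1,\dots,x_n$. By Cauchy–Schwarz and (1.4),
$$n\le C_0^2\Big(\frac8{3\pi}\Big)^2(\sqrt n+1)^2.$$
Letting $n\to\infty$ gives $C_0\ge3\pi/8$. ∎

The next statement improves the constant $2$ given by [HM1].

**Corollary 3.2.** *Let $A,B$ be $C^*$-algebras.*

*(i) Every c.b. map $T\colon A\to B^*$ factors as $T=T_2T_1$ through the $\ell_\infty$-direct sum of a row and a column Hilbert space, with $\|T_1\|_{cb}\|T_2\|_{cb}\le\frac\pi2\|T\|_{cb}$.*

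*(ii) If $A\subset A_1$ and $B\subset B_1$ are inclusions of $C^*$-algebras, every j.c.b. form $U$ on $A\times B$ extends to $A_1\times B_1$ with j.c.b. norm at most $\frac\pi2\|U\|_{jcb}$.*

**Proof.** Write the form as $u+v$ by Theorem 0.4. The maps associated with $u$ and $v$ factor through a row space and a column space respectively (see [PS, 1.4]). We may take the first factors completely contractive, and the second factors of c.b. norms $\|u\|_{cb}$ and $\|{}^tv\|_{cb}$. Their sum gives (i). For (ii), extend $u$ and ${}^tv$ separately, using the injectivity of the Haagerup tensor product. ∎

## §4. Application to bimodule maps

Let $\mathcal N\subset\mathcal M$ be an inclusion of finite factors with $\mathcal N'\cap\mathcal M=\mathbb C$. Wan and Wu [WW, §3] proved that every bounded $\mathcal N$-bimodule map $\Phi$ on $L_2(\mathcal M)$ satisfies
$$\|\Phi\|_{2\to2}\le\tfrac\pi2\,\|\Phi\|_{\infty\to1}.\tag{4.1}$$
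They conjectured that $\pi/2$ is the best constant over all such inclusions.

**Theorem 4.1.** *There are such an inclusion and a nonzero bimodule map for which (4.1) is an equality.*

**Proof.** Take $n=3$ and $\Lambda=\{1\}$. The algebras $\mathcal M=\mathcal S''$ and $\mathcal N=\{x_2,x_3\}''$ are free group factors, and $L_2(\mathcal M)=\mathcal F$.

Cut each word containing the letter $1$ just before its first occurrence and just after its last. This exhibits $L_2(\mathcal M)\ominus L_2(\mathcal N)$ as a direct sum of copies of the bimodule $L_2(\mathcal N)\otimes L_2(\mathcal N)$. That bimodule has no nonzero central vector, since no nonzero Hilbert–Schmidt operator commutes with a $\mathrm{II}_1$ factor. Hence $\mathcal N'\cap\mathcal M=\mathbb C$.

Left and right multiplication by $x_2$ and $x_3$ preserve the number of letters equal to $1$. So $J$ is an $\mathcal N$-bimodule map, and $\|J\|_{2\to2}=1$. By Proposition 2.7 and Kaplansky's theorem, $\|J\|_{\infty\to1}\le2/\pi$. Together with (4.1), this gives equality. ∎

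## References

[AJP] R. Araiza, M. Junge and C. Palazuelos. On a question of Blecher, Pisier, Shlyakhtenko. arXiv:2406.05302.

[B] D. Blecher. Generalizing Grothendieck's program. In *Function spaces*, Lecture Notes in Pure and Applied Math. 136, Marcel Dekker, 1992.

[BKS] A. Bandeira, C. Kennedy and A. Singer. Approximating the little Grothendieck problem over the orthogonal and unitary groups. Math. Program. 160 (2016) 433–475.

[BMMN] M. Braverman, K. Makarychev, Y. Makarychev and A. Naor. The Grothendieck constant is strictly smaller than Krivine's bound. Forum Math. Pi 1 (2013) e4.

[BoKS] M. Bożejko, B. Kümmerer and R. Speicher. $q$-Gaussian processes: non-commutative and classical aspects. Comm. Math. Phys. 185 (1997) 129–154.

[EH] D. Evans and R. Høegh-Krohn. Spectral properties of positive maps on $C^*$-algebras. J. London Math. Soc. 17 (1978) 345–355.

[EJR] E. Effros, M. Junge and Z.J. Ruan. Integral mappings and the principle of local reflexivity for noncommutative $L^1$-spaces. Ann. of Math. 151 (2000) 59–92.

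[ER] E. Effros and Z.J. Ruan. A new approach to operator spaces. Canad. Math. Bull. 34 (1991) 329–337.

[G] A. Grothendieck. Résumé de la théorie métrique des produits tensoriels topologiques. Bol. Soc. Mat. São Paulo 8 (1956) 1–79.

[H] U. Haagerup. The Grothendieck inequality for bilinear forms on $C^*$-algebras. Adv. Math. 56 (1985) 93–116.

[HI] U. Haagerup and T. Itoh. Grothendieck type norms for bilinear forms on $C^*$-algebras. J. Operator Theory 34 (1995) 263–283.

[HJM] S. Heilman, C. Jones and G. Malavolta. Sharper bounds for the complex Grothendieck constant. arXiv:2609.25462.

[HM1] U. Haagerup and M. Musat. The Effros–Ruan conjecture for bilinear forms on $C^*$-algebras. Invent. Math. 174 (2008) 139–163.

[HM2] U. Haagerup and M. Musat. Factorization and dilation problems for completely positive maps on von Neumann algebras. Comm. Math. Phys. 303 (2011) 555–594.

[HT] U. Haagerup and S. Thorbjørnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{red}(F_2))$ is not a group. Ann. of Math. 162 (2005) 711–775.

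[L] F. Lehner. Computing norms of free operators with matrix coefficients. Amer. J. Math. 121 (1999) 453–486.

[P1] G. Pisier. Grothendieck's theorem for noncommutative $C^*$-algebras, with an appendix on Grothendieck's constants. J. Funct. Anal. 29 (1978) 397–415.

[P2] G. Pisier. *Introduction to operator space theory.* Cambridge Univ. Press, 2003.

[PS] G. Pisier and D. Shlyakhtenko. Grothendieck's theorem for operator spaces. Invent. Math. 150 (2002) 185–217. Numbering as in arXiv:math/0108205.

[R] R. Rietz. A proof of the Grothendieck inequality. Israel J. Math. 19 (1974) 271–276.

[RV] O. Regev and T. Vidick. Elementary proofs of Grothendieck theorems for completely bounded norms. J. Operator Theory 71 (2014) 491–506.

[VDN] D. Voiculescu, K. Dykema and A. Nica. *Free random variables.* CRM Monograph Series 1, Amer. Math. Soc., 1992.

[WW] J. Wan and J. Wu. Bimodule Grothendieck inequalities. arXiv:2611.40379.
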